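# Finding the Next Prime and Testing Intervals for Primes Below the Square-Root Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** A single integer can be tested for primality in polynomial time, but the best recorded worst-case bound for finding the least prime above $x$, or for deciding whether an arbitrary subinterval of $(x,2x]$ contains a prime, is $x^{1/2+o(1)}$. It dates from 1987. We solve both problems in time $x^{183/520+o(1)}=O(x^{0.352})$ by randomized algorithms, for every input and with no unproved hypothesis. Tao, Croot, and Helfgott conjectured that intervals of length $x^{1/2+\eta}$ can be tested deterministically in time $x^{1/2-\eta+o(1)}$ for some $\eta>0$. We prove the one-sided-error and the nonuniform versions of this conjecture for intervals of all lengths. Its uniform deterministic version remains open. Our main tool is a deterministic algorithm for the parity of the number of primes in a short segment of an arithmetic progression, with a cost bound independent of the modulus.

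# PART I: The Problems and Our Results (Outline)

## 1. Known Bounds and Our Main Results

### 1.1. Prime-finding: problems and earlier studies

A random integer near $x$ is prime with probability about $1/\ln x$, so sampling quickly produces *some* large prime. Sampling does not tell us whether we have skipped a prime, or whether a prescribed interval has none. These are the tasks we study.

**Problem 0: Interval Test.**
INPUT: integers $x\le x_1\le x_2\le 2x$.
OUTPUT: YES if $I=(x_1,x_2]$ contains a prime, NO otherwise.

**Problem 1: Next Prime.**
INPUT: a positive integer $x$.
OUTPUT: the least prime exceeding $x$.

One can scan consecutive integers with the primality test of [AKS04]. This is conjectured to take polylogarithmic time. The gap theorem of Baker, Harman, and Pintz [BHP01], however, only guarantees $x^{0.525+o(1)}$, and the Riemann Hypothesis is only known to give $x^{1/2+o(1)}$. Odlyzko observed that bisection combined with the algorithm of [LO87] for $\pi(x)$ reaches $x^{1/2+o(1)}$ unconditionally (see [TCH12]). An elementary algorithm for $\pi(x)$ with the same exponent appears in [HKM22]. This bound is known as the *square-root barrier*. To our knowledge no smaller exponent has been stated for Problem 1, or for Problem 0 with unrestricted $I$, even for randomized algorithms.

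### 1.2. The parity method and its limitations

Tao, Croot, and Helfgott [TCH12], reporting on the Polymath4 project, conjectured that for some $\eta>0$ Problem 0 has a deterministic solution in time $x^{1/2-\eta+o(1)}$ whenever $x_2-x_1\le x^{1/2+\eta}$. They proved such a bound for the case $q=1$ of the following problem.

**Problem 2: Parity in a Progression.**
INPUT: an interval $I$ as in Problem 0 and integers $q\ge1$ and $r$ of $O(\log x)$ bits.
OUTPUT: the parity of the number of primes $p\in I$ with $p\equiv r\pmod q$.

They also obtained a power saving for evaluating the polynomial $\sum_{p\in I}t^p$ modulo 2, which covers small moduli $q$. Evaluating this polynomial at a random point yields a randomized interval test, but only for lengths up to $x^{1/2+\eta}$ and with a small saving $\eta$. For Problem 2 with $q=1$ and short intervals, Lelechenko [L13] obtained the explicit exponent $7/15=0.466\ldots$.

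### 1.3. Our time bounds

We count bit operations on a random access machine. Note that $183/520=0.35192\ldots$.

**Theorem 1.1 (Main Theorem 1).** *For every integer $\nu\ge1$, a randomized algorithm solves Problem 0 in time $\nu\,x^{183/520+o(1)}$. Its answer YES is always correct. If $I$ contains a prime, it answers YES with probability at least $1-e^{-\nu}$.*

**Theorem 1.2 (Main Theorem 2).** *For every integer $\nu\ge1$, a randomized algorithm running in time $\nu\,x^{183/520+o(1)}$ outputs the least prime exceeding $x$ with probability at least $1-e^{-\nu}$. Otherwise it outputs a larger prime or reports failure.*

**Theorem 1.3 (Main Theorem 3).** *For every $x$ there is a string of $O(\log^6x)$ bits, given which one fixed deterministic algorithm solves Problem 0 for every $I\subseteq(x,2x]$ in time $x^{183/520+o(1)}$. A uniformly random string has this property with probability at least $1-1/x$.*

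All three results rest on the following deterministic one.

**Theorem 1.4 (Main Theorem 4).** *Let $x^{4/9}\le h\le x^{5/8}$. For intervals of length at most $h$, Problem 2 can be solved deterministically in time $(xh)^{3/13}x^{o(1)}$, uniformly in $q$ and $r$.*

## 2. Subdivision with exclusion/inclusion tests: overview

We locate the next prime by repeatedly halving an interval of length $h\approx x^{0.525}$. Each step applies an *exclusion/inclusion (e/i) test*. The test either certifies that an interval contains a prime (inclusion) or claims, with a small probability of error, that it contains none (exclusion). It has three layers.

**(i) Isolation.** If $I$ contains any primes, then a suitably random progression $r \bmod q$ contains exactly one of them with probability $1/\log^{O(1)}x$. An odd answer to Problem 2 certifies inclusion. We do not know how many primes $I$ contains, so we must handle moduli of all sizes.

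**(ii) From parity to divisor sums.** Let $\omega(n)$ and $\tau(n)$ count the prime divisors and all positive divisors of $n$, and let $\mu$ be the Möbius function. As in [TCH12], we use
$$2^{\omega(n)}=\sum_{d^2\mid n}\mu(d)\,\tau(n/d^2). \tag{2.1}$$
For $n>1$ the left side is $2$ modulo $4$ at prime powers and $0$ modulo $4$ elsewhere. We sum (2.1) over the progression. Each $d\le Y$ leads to counting lattice points under a hyperbola, and we list the terms with $d>Y$ individually.

**(iii) Shared tables.** We cut all these hyperbolas into short arcs. In suitable integer coordinates every arc is close to an entry of a single table of size about $m^6$, where $m$ is a parameter. The table gives the correct count except at lattice points very near the hyperbola. The divisor bound shows that there are few such points, and we correct them one by one.

With $Z=qY$, the dominant costs are $m^6$ for the table, $(xZ/m^2)^{1/3}$ for the terms $d\le Y$, and $h/Z$ for the terms $d>Y$. They balance at $(xh)^{3/13}$.

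## 3. New ingredients, related works, and what remains open

### 3.1. New ingredients and related works

The new ingredients are a parity algorithm whose cost is uniform in the modulus, one table serving all $d$ and all residue classes at once, and the combination of these with isolation.

The use of (2.1) modulo 4, with separate treatment of small and large $d$, is due to [TCH12]. Reducing existence to parity by random isolation is the idea of Valiant and Vazirani [VV86]. Subdivision driven by repeated randomized tests that certify inclusion is used for polynomial roots in [P18], whose terminology we follow.

The dissection of a hyperbola by tangents with Farey slopes is due to Voronoi [V03]. Sladkey [S12] developed it into an exact algorithm, and our coordinates in Sec. 5.4 are essentially his. The observation that different Farey arcs nearly coincide after an integer change of coordinates underlies the method of Bombieri and Iwaniec [BI86]. Hiary [H11] used precomputed families of short sums to evaluate the zeta function. Recently Li [L26] computed a single sum $\sum_{n\le z}\tau(n)$ in expected time $z^{9/28+o(1)}$ by analytic means. We need many such sums, restricted to progressions, and we prove the required deterministic estimate from scratch.

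### 3.2. What remains open

Our answers NO are not certified, and we cannot construct the string of Theorem 1.3 deterministically within the stated time. Thus we do not prove the conjecture of [TCH12] in its original uniform deterministic form. The only random step is the choice of progressions in Sec. 7.1.

### 3.3. Organization

In Part II we compute divisor sums in progressions. In Part III we deduce Main Theorem 4, build the e/i test, and prove Main Theorems 1–3.

# PART II: Divisor Sums in Progressions with Shared Tables

**Organization of Part II:** Sec. 4 collects background and a lemma on sums of integer parts. Sec. 5 applies this lemma to the hyperbola.

## 4. Background

### 4.1. Notation

- We assume that $x$ exceeds a suitable absolute constant. Smaller inputs are treated by direct search.
- $O^*(B)$ stands for $B\,x^{o(1)}$, uniformly in all other parameters.
- An operation is *cheap* if it takes time $(\log x)^{O(1)}$.
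- $\{t\}$ is the fractional part of $t$, and $\|t\|$ is the distance from $t$ to the nearest integer.

### 4.2. Quoted results

**(F1)** Testing an integer of $O(\log x)$ bits for primality is cheap [AKS04].

**(F2)** $\tau(n)=x^{o(1)}$ for $1\le n\le x^{O(1)}$.

**(F3)** It is cheap to count the integer points of a bounded planar region defined by $O(1)$ linear inequalities with integer coefficients of $O(\log x)$ bits [B94].

**(F4)** Consider a real number built from integers of $O(\log x)$ bits by $O(1)$ arithmetic operations and extractions of roots of bounded order. Computing its sign and its integer part exactly is cheap. This follows from Liouville's inequality, since the number has bounded degree and logarithmic height $O(\log x)$. All real numbers on which our algorithms operate are of this kind.

**(F5)** Given a list of positive integers and a list of primes, with $B$ bits in total, one can find for each listed integer all its listed prime divisors in overall time $B(\log B)^{O(1)}$ [B08].

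**(F6)** For every integer $Q\ge2$ there are more than $Q/(3\ln 2Q)$ primes in $(Q,2Q]$ [F45].

**(F7)** For all sufficiently large $y$ the interval $[y-y^{21/40},y]$ contains a prime [BHP01].

### 4.3. Sums of integer parts via templates

A *template of length $H$* is a real function $\varphi$ on $H$ consecutive integers, where $H\le x$ is a power of two.

**Lemma 4.1.** *A template $\varphi$ of length $H$ can be preprocessed in time $O^*(H)$ so that the following holds. Let $K$ be an initial segment of its domain. Suppose we are given reals $s,\delta$, a polynomial $g\in\mathbb Z[k]$ of degree at most two, and a function $F$ whose integer parts are cheap to evaluate, such that*
$$|F(k)-\varphi(k)-g(k)-s|\le\delta\qquad(k\in K).$$
*Then $\sum_{k\in K}\lfloor F(k)\rfloor$ can be computed in time*
$$O^*\bigl(1+\#\{k\in K:\ \|F(k)\|\le2\delta\}\bigr).$$

*Proof.* Halve the domain recursively. For each resulting block store the sum of the values $\lfloor\varphi(k)\rfloor$ and the list of its indices sorted by $\{\varphi(k)\}$. The segment $K$ is a disjoint union of $O(\log 2H)$ blocks. We have
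$$\lfloor\varphi(k)+g(k)+s\rfloor=\lfloor\varphi(k)\rfloor+g(k)+\lfloor s\rfloor+\mathbf 1\bigl[\{\varphi(k)\}\ge1-\{s\}\bigr],$$
so one binary search gives the sum of the left side over a block.

This integer part equals $\lfloor F(k)\rfloor$ unless $\|\varphi(k)+s\|\le\delta$. The indices with the latter property occupy at most two contiguous parts of each sorted list. Locate them by binary search and correct their terms individually. Each of them satisfies $\|F(k)\|\le2\delta$. ∎

We call the indices with $\|F(k)\|\le 2\delta$ *suspect*.

## 5. Counting lattice points under a hyperbola

### 5.1. The estimate and a first reduction

For a positive $z\in\mathbb Z+\frac12$ and coprime integers $q\ge 1$ and $r$, write
$$D(z;q,r):=\sum_{\substack{1\le n<z\\ n\equiv r\ (q)}}\tau(n)=\#\{(a,b)\in\mathbb Z_{>0}^2:\ ab<z,\ ab\equiv r\ (\mathrm{mod}\ q)\}.$$
No integer point lies on the hyperbola $ab=z$.

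**Proposition 5.1.** *Let $m$ be an integer with $16\le m\le x$. After a precomputation that depends only on $m$ and takes time $O^*(m^6)$, every value $D(z;q,r)$ with $z\le3x$ and $q\le x$ can be computed deterministically in time*
$$O^*\bigl(qm^2+(zq/m^2)^{1/3}\bigr).$$

The proof occupies the rest of this section. The solutions of $ab\equiv r\pmod q$ form at most $q$ cosets
$$\Gamma=(a_0,b_0)+q\mathbb Z^2,\qquad 1\le a_0,b_0\le q,$$
which we list in time $O^*(q)$. By symmetry in $a$ and $b$,
$$D(z;q,r)=\sum_\Gamma\Bigl(2N(\Gamma)-\#\bigl(\Gamma\cap[1,\sqrt z]^2\bigr)\Bigr),$$
where
$$N(\Gamma):=\#\{(a,b)\in\Gamma:\ 1\le a\le\sqrt z,\ b\ge1,\ ab<z\}.$$
Each subtracted term is cheap.

Put $X:=z/q^2$. If $X\le m^4$, there are at most $\sqrt z\le qm^2$ values of $a$ in all the cosets together, and we treat them one by one. Henceforth let $X>m^4$, and put
$$W:=\max\{m^2,\lceil(X/m^2)^{1/3}\rceil\}.$$
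Then
$$m^2\le W\le\sqrt X,\qquad X\le m^2W^3. \tag{5.1}$$
It suffices to compute all the $N(\Gamma)$ in total time $O^*(qW)$. We will charge suspect indices to the points of the set
$$\mathcal N:=\{(a,b)\in\mathbb Z^2:\ ab\equiv r\ (\mathrm{mod}\ q),\ |ab-z|\le120\,q^2W\}.$$

**Observation 5.1.** $\#\mathcal N=O^*(qW)$.

*Proof.* Since $\sqrt X>256$, we have $120q^2W\le120q^2\sqrt X<z/2$. Thus $ab$ is a positive integer below $3z/2$, and it takes at most $240qW+1$ values. Each value $n$ comes from $2\tau(n)$ points. Apply (F2). ∎

We split $N(\Gamma)$ into the *steep part*, where $a\le\sqrt{z/W}$, and the *central part*, where $\sqrt{z/W}<a\le\sqrt z$.

### 5.2. The steep part

**Templates.** For every power of two $H\le m$, prepare the templates
$$\varphi(k)=\sigma_1k+\sigma_2k^2,\qquad 0\le k<H,$$
where $\sigma_1,\sigma_2\in[0,1)$ are multiples of $H^{-2}$ and $H^{-3}$, respectively. Their total length is $\sum_H H^6=O(m^6)$.

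**Counting.** Write $a=q\alpha$, so that $\alpha$ advances in unit steps within a coset. By (5.1), $\alpha\le\sqrt{X/W}\le mW$. The column with abscissa $a$ contributes
$$\lfloor X/\alpha-b_0/q\rfloor+1$$
points. Treat the at most $W$ columns with $\alpha<W$ directly.

For each power of two $H\le m$, cut the columns with $HW\le\alpha<2HW$ into at most $W$ runs of at most $H$ consecutive columns. On a run starting at $\alpha_0$,
$$\frac X{\alpha_0+k}=\frac X{\alpha_0}-\frac X{\alpha_0^2}k+\frac X{\alpha_0^3}k^2-\frac{Xk^3}{\alpha_0^3(\alpha_0+k)}.$$
By (5.1) the last term has absolute value at most $X/(HW^4)\le1/H$. Put the integer parts of the coefficients of $k$ and $k^2$ into $g$. Round their fractional parts down to admissible values $\sigma_1$ and $\sigma_2$, at the price of an error of at most $1/H$ each. Lemma 4.1 then applies to $F(k)=X/(\alpha_0+k)-b_0/q$ with $\delta=3/H$.

**Suspect columns.** A suspect column contains a point $(a,b)\in\Gamma$ with $|b-z/a|\le6q/H$. Since $a<2qHW$, we get $|ab-z|\le12q^2W$, so the point lies in $\mathcal N$. Distinct columns and cosets give distinct points. By Observation 5.1, the steep parts of all the cosets take total time $O^*(qW)$.

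### 5.3. The central part: Voronoi's dissection

For coprime positive integers $u,v$ consider the form $\ell(a,b)=ua+vb$, and write
$$P:=uv,\qquad J:=2\sqrt{Pz}.$$
The line $\ell=J$ touches the hyperbola at the point $(\sqrt{zv/u},\sqrt{zu/v})$, whose abscissa we denote by $a_\ell$. Primed letters refer to a second form $\ell'$.

Call $(\ell,\ell')$ a *pair* if $u'v-uv'=1$, and call the region $a_{\ell'}<a\le a_\ell$ its *strip*. Write
$$\gamma:=\sqrt{PP'},\qquad c:=u'v+uv',\qquad\text{so that}\quad c^2=4\gamma^2+1.$$

Start with the pairs $(ka+b,\ (k+1)a+b)$ for $1\le k<W$. Whenever a pair has $\gamma<W$, replace it by $(\ell,\ell+\ell')$ and $(\ell+\ell',\ell')$. This splits its strip in two and increases $PP'$. Call the pairs left at the end *final*.

**Observation 5.2.** *There are $O^*(W)$ final pairs, and they can be listed in time $O^*(W)$. Each has $\gamma\ge W$. Their strips partition the region $\sqrt{z/W}<a\le\sqrt z$.*

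*Proof.* With $n=uv'$ we have $u'v=n+1$ and $\gamma^2=n(n+1)$. Hence at most $\sum_{n<W}\tau(n)\tau(n+1)=O^*(W)$ pairs are ever split. The other claims hold by construction. ∎

Fix a final pair and a coset $\Gamma$. A point with $a,b>0$ that satisfies $\ell<J$ or $\ell'<J'$ lies below the hyperbola, because $4Pab\le\ell^2$ and $4P'ab\le\ell'^2$. The quantities $a,\ell,\ell'$ are integers on $\Gamma$, so the irrational bounds on them can be rounded. By (F3) and inclusion–exclusion, it is cheap to count such points of $\Gamma$ in the strip.

The remaining points to be counted in the strip are the points of $\Gamma$ in the closed curvilinear triangle $\Delta$ bounded by the two tangents and the arc between their points of contact.

### 5.4. A curvilinear triangle as a sum of integer parts

Use the unimodular coordinates $j=\ell(a,b)$ and $j'=\ell'(a,b)$. In them $\Gamma$ becomes a coset $(j_0,j_0')+q\mathbb Z^2$. We have $a=vj'-v'j$ and $b=u'j-uj'$, and so
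$$ab=c\,jj'-Pj'^2-P'j^2. \tag{5.2}$$
This formula is symmetric in primed and unprimed letters. So is the only property of $a$ that we will need: it is strictly increasing in one of $j,j'$ and strictly decreasing in the other. We may therefore interchange the two forms if necessary and assume that
$$P\le\gamma\le P'.$$

The two points of contact are $(J,\ c\sqrt{z/P})$ and $(J^*,J')$, where $J^*:=c\sqrt{z/P'}$. Along the arc between them $j$ is monotone. Solving $ab=z$ for $j'$ gives
$$\Delta=\{(j,j'):\ J\le j\le J^*,\ J'\le j'\le f(j)\},\qquad f(j):=\frac{cj-\sqrt{j^2-J^2}}{2P}.$$
The sign of the square root is determined by the condition $f(J^*)=J'$. Furthermore,
$$J^*-J=(c-2\gamma)\sqrt{z/P'}\ \le\ (c-2\gamma)\sqrt{z/P}=f(J)-f(J^*).$$
Since $f$ is convex, it follows that
$$f(j)\le f(J)-(j-J)\qquad(J\le j\le J^*). \tag{5.3}$$

Write $j=J+qy$. The *rows* $j\equiv j_0\pmod q$ that meet $\Delta$ are given by $y=k+\beta\le y^*$ for $k=0,1,\dots$. Here $\beta\in[0,1)$ is fixed and $y^*:=(J^*-J)/q$. Row $k$ contains
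$$\lfloor F(k)\rfloor+1-\lceil(J'-j_0')/q\rceil$$
points of $\Gamma\cap\Delta$, where $F(k):=(f(j)-j_0')/q$. It remains to sum the values $\lfloor F(k)\rfloor$. Substituting $J=2q\sqrt{PX}$, we find that
$$F(k)=s+\sigma k-\rho(k+\beta),\qquad \rho(y):=\sqrt{\lambda^2y+\frac{y^2}{4P^2}}, \tag{5.4}$$
where
$$\sigma:=\frac c{2P},\qquad\lambda:=X^{1/4}P^{-3/4},\qquad s:=\frac{f(J)-j_0'}q+\sigma\beta.$$

**Lemma 5.1.** *We have $y^*\le\lambda^2/4$, $\ \lambda (y^*)^{3/2}\le m^2$, and $(y^*)^2\le P$.*

*Proof.* We have $c-2\gamma=1/(c+2\gamma)\le1/(4\gamma)$ and $P'=\gamma^2/P$. Hence
$$y^*\le\frac{\sqrt{XP}}{4\gamma^2}.$$
The bound $\gamma\ge P$ gives the first claim. The bound $\gamma\ge W$ and (5.1) give
$$\lambda (y^*)^{3/2}\le\frac X{8W^3}\le m^2,\qquad\frac{(y^*)^2}P\le\frac X{16W^4}\le1.\qquad∎$$

### 5.5. Templates for the triangles

**Templates.** For all powers of two $H\ge 4$ and $\kappa$ such that
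$$\sqrt H\le\kappa,\qquad\kappa H^{3/2}\le m^2, \tag{5.5}$$
put
$$\varepsilon:=\kappa^{1/3}m^{-2/3}H^{-1/2}.$$
By (5.5), $H\le m$ and $\varepsilon\le1/H$. Prepare the templates
$$\varphi(k)=\tilde\sigma k-\tilde\lambda\sqrt{k+\tilde\beta},\qquad H\le k<2H,$$
where

- $\tilde\sigma\in[0,1)$ is a multiple of $\varepsilon/H$,
- $\tilde\lambda\in[0,2\kappa)$ is a multiple of $\varepsilon/\sqrt H$,
- $\tilde\beta\in[0,1)$ is a multiple of $\varepsilon\sqrt H/\kappa$.

None of these steps exceeds the length of its range. For given $H$ and $\kappa$, the total length of the templates is therefore
$$O\Bigl(H\cdot\frac H\varepsilon\cdot\frac{\kappa\sqrt H}\varepsilon\cdot\frac\kappa{\varepsilon\sqrt H}\Bigr)=O\bigl(H^2\cdot m^2\cdot\kappa H^{3/2}\bigr)=O(m^6).$$
There are $O(\log^2m)$ choices of $(H,\kappa)$. Together with the templates of Sec. 5.2, this completes the precomputation. It does not involve $z$, $q$, or $r$.

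**Counting.** Treat the rows $k<4$ directly. Group the others by the power of two $H\ge4$ with $H\le k<2H$. A nonempty group is an initial segment of this range and has $H\le y^*$.

Let $\kappa$ be the power of two with $\kappa\le\lambda<2\kappa$. Lemma 5.1 shows that (5.5) holds. Since $P=X^{1/3}\lambda^{-4/3}$, we have $\varepsilon P\lambda\sqrt H=(\kappa/\lambda)^{1/3}(X/m^2)^{1/3}$. By $X>m^4$ and (5.1),
$$1\le\varepsilon P\lambda\sqrt H\le W. \tag{5.6}$$

Round $\{\sigma\}$, $\lambda$, and $\beta$ down to admissible values $\tilde\sigma$, $\tilde\lambda$, and $\tilde\beta$. For a row $y=k+\beta$ of the group, Lemma 5.1 and (5.6) give
$$0\le\rho(y)-\lambda\sqrt y\le\frac{y^2}{8P^2\lambda\sqrt y}\le\frac1{8P\lambda\sqrt H}\le\varepsilon. \tag{5.7}$$
The three rounding errors are nonnegative and satisfy
$$(\{\sigma\}-\tilde\sigma)k\le2\varepsilon,\qquad(\lambda-\tilde\lambda)\sqrt{k+\tilde\beta}\le2\varepsilon,\qquad\lambda\Bigl(\sqrt{k+\beta}-\sqrt{k+\tilde\beta}\Bigr)\le\varepsilon.$$
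Hence Lemma 4.1 applies to (5.4) with $g(k)=\lfloor\sigma\rfloor k$ and $\delta=6\varepsilon$. Apart from its suspect rows, a triangle thus costs $O^*(1)$ per coset.

### 5.6. Counting the suspect rows

**Lemma 5.2.** *The total number of suspect rows, over all cosets and all final pairs, is $O^*(qW)$.*

*Proof.* On each suspect row choose a point $(j,j')$ of $\Gamma$ such that
$$|j'-f(j)|\le12\varepsilon q\le3q.$$
The last inequality holds because $\varepsilon\le1/H\le1/4$.

*(a) The chosen point lies in $\mathcal N$.* By (5.2), $ab-z$ is a quadratic polynomial in $j'$ with leading coefficient $-P$ and roots $f(j)$ and $f(j)+2q\rho(y)$. Hence
$$|ab-z|\le12\,\varepsilon Pq^2\bigl(12\varepsilon+2\rho(y)\bigr).$$
We have $\rho(y)\le\lambda\sqrt{2H}+\varepsilon$ by (5.7), and $\varepsilon\le1\le\lambda\sqrt H/2$. So the last factor is at most $10\lambda\sqrt H$, and (5.6) gives $|ab-z|\le120q^2W$.

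*(b) Chosen points with $j'\ge J'$ are all distinct.* Since $j-J\ge4q$, (5.3) gives $j'\le f(J)$. Thus the point lies in the rectangle $[J,J^*]\times[J',f(J)]$. On this rectangle $a$ attains its extreme values only at the corners $(J,f(J))$ and $(J^*,J')$. These are the points of contact, and they are not integer points. The chosen point therefore lies inside the strip of its own pair, so it determines the pair, the coset, and the row. By (a) and Observation 5.1 there are $O^*(qW)$ such rows.

*(c) For a fixed pair and coset, only $O(1)$ chosen points have $j'<J'$.* Such a point has $0<J'-3q\le j'<J'$, which leaves at most three values of $j'$. Identity (5.2) can be rewritten as
$$4P'ab=j'^2-(cj'-2P'j)^2.$$
Since $j'^2<J'^2=4P'z$, part (a) yields
$$(cj'-2P'j)^2\le4P'(z-ab)\le480\,q^2P'W.$$
For fixed $j'$, the quantity $cj'-2P'j$ changes in steps of $2P'q$ from row to row. It takes at most $1+\sqrt{480W/P'}\le23$ admissible values, because $P'\ge\gamma\ge W$. By Observation 5.2 there are $O^*(qW)$ such rows in all. ∎

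The central parts thus take total time $O^*(qW)$, as do the steep parts. Since $qW=O\bigl(qm^2+(zq/m^2)^{1/3}\bigr)$, this proves Proposition 5.1. ∎

# PART III: From Divisor Sums to Prime-Finding

**Organization of Part III:** Sec. 6 solves Problem 2. Sec. 7 turns the solution into an e/i test. Sec. 8 solves Problems 0 and 1.

## 6. The parity of the number of primes in a progression

### 6.1. Parameters

Let $x^{4/9}\le h\le x^{5/8}$, and put
$$T:=(xh)^{3/13},\qquad m:=\lceil T^{1/6}\rceil,\qquad Z:=h/T.$$
The lower bound on $h$ is equivalent to $T\ge x^{1/3}$. The upper bound is equivalent to $h\le T^{5/3}$. Also $xh=T^{13/3}$. Consequently
$$x^{1/3}\le T,\qquad1\le Z\le T^{2/3}\le x^{1/4},\qquad Zm^2=O(T),\qquad(xZ/m^2)^{1/3}\le T. \tag{6.1}$$

### 6.2. The algorithm

**Algorithm 6.1.** *Parity in a progression.*

INPUT: an interval $I=(x_1,x_2]\subseteq(x,2x]$ of length at most $h$ and integers $q,r$. Write $A:=\{n\in I:\ n\equiv r\pmod q\}$.

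INITIALIZATION: If $\gcd(q,r)>1$, the only possible prime in $A$ is $\gcd(q,r)$; test it and stop. If $q>Z$, test all elements of $A$ for primality and stop. Otherwise put $Y:=\lfloor Z/q\rfloor\ge1$ and perform the precomputation of Proposition 5.1.

COMPUTATIONS:

1. Write $z_{i,d}:=\lfloor x_i/d^2\rfloor+\frac12$, and let $r_d\equiv rd^{-2}\pmod q$. Compute
$$S_1:=\sum_{\substack{d\le Y\\ \gcd(d,q)=1}}\mu(d)\bigl(D(z_{2,d};q,r_d)-D(z_{1,d};q,r_d)\bigr).$$
2. List all pairs $(d,k)$ with $d>Y$ and $d^2k\in A$. Compute modulo 4 the sum $S_2$ of $\mu(d)\tau(k)$ over this list.
3. Compute the number $E$ of powers $p^t\in A$ with $p$ prime and $t\ge2$.

OUTPUT: $(S_1+S_2)/2-E$ modulo 2.

*Correctness.* Past the initialization, every element of $A$ is coprime to $q$. Summing (2.1) over $A$ therefore gives $S_1+S_2=\sum_{n\in A}2^{\omega(n)}$. Modulo 4 this is twice the number of prime powers in $A$. Hence the output is the parity of the number of primes in $A$.

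### 6.3. Its cost: proof of Main Theorem 4

*Initialization.* If $q>Z$, then $\#A\le h/q+1\le T+1$, and (F1) applies. Otherwise the precomputation costs $O^*(m^6)=O^*(T)$, and $Z/2\le qY\le Z$.

*Step 1.* Obtain $\mu(d)$ for $d\le Y$ by sieving. By Proposition 5.1 and (6.1), the divisor sums cost
$$\sum_{d\le Y}O^*\Bigl(qm^2+\Bigl(\frac{xq}{d^2m^2}\Bigr)^{1/3}\Bigr)=O^*\Bigl(Zm^2+\Bigl(\frac{xZ}{m^2}\Bigr)^{1/3}\Bigr)=O^*(T).$$

*Step 2: listing.* For each $d$ coprime to $q$ with $Y<d\le x^{1/3}$, the admissible $k$ form one residue class modulo $q$ in an interval of length at most $h/d^2$. Listing them costs
$$O^*\bigl(x^{1/3}+h/(qY)\bigr)=O^*(T).$$
If $d>x^{1/3}$, then $k<2x^{1/3}$. For each such $k$, scan the interval $\sqrt{x_1/k}<d\le\sqrt{x_2/k}$, whose length is at most $h/(2\sqrt{xk})$. This costs $O^*(x^{1/3}+hx^{-1/3})=O^*(T)$ in total.

*Step 2: summing.* Sort the list by $n=d^2k$. For each $n$ that occurs, let $d_n$ be the largest listed $d$. The list contains every $d>Y$ with $d^2\mid n$, so $n=d_n^2w$ with $w$ squarefree.

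Apply (F5) to all the $d_n$ and all primes up to $(2x)^{1/4}$. Since $d_n\le\sqrt{2x}$, the part of $d_n$ left after removing these primes is 1 or a prime. This factors all the $d_n$ in time $O^*(T)$. Now test each $w$ by (F1).

- If $w$ is 1 or a prime, we have the complete factorization of $n$, and each term $\mu(d)\tau(n/d^2)$ is cheap.
- If $w$ is composite, at least two primes have odd exponents in $n/d^2$. Then $4\mid\tau(n/d^2)$ for every listed $d$, and we discard $n$.

*Step 3.* For each $t$ with $2\le t\le\log_2(2x)$, at most $1+h/\sqrt x$ integers $p$ satisfy $p^t\in I$. Testing them all costs $O^*(T)$.

This proves Theorem 1.4. ∎

## 7. A randomized e/i test

### 7.1. Isolation by a random progression

Let $L$ be the least power of two with $L\ge\log_2(2x)$. A *random progression* $r \bmod q$ is obtained from three uniform choices:

1. choose $i\in\{1,\dots,L\}$ and put $Q=2^i$;
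2. choose an integer $q\in(Q,2Q]$;
3. choose an integer $r\in[0,2Q)$.

A block of $O(\log x)$ random bits suffices for these choices.

**Lemma 7.1.** *Let $S\subseteq(x,2x]$ be a set of $K$ integers, where $1\le K\le x^{5/8}$. A random progression contains exactly one element of $S$ with probability at least $1/(144L^4)$.*

*Proof.* There is a power of two $Q$ with $6KL^2\le Q<12KL^2$. Since $x$ is large, $Q\le x$, so this $Q$ is chosen with probability $1/L$. Condition on that event. By (F6) there are at least $Q/(3L)$ primes in $(Q,2Q]$.

Fix $n\in S$. At most $KL\le Q/(6L)$ primes divide a difference $n-n'$ with $n'\in S\setminus\{n\}$. So with probability at least $1/(6L)$ the modulus $q$ divides none of these differences. Given such a $q$, we have $r\equiv n\pmod q$ with probability at least $1/(2Q)$, and then the progression meets $S$ exactly in $\{n\}$.

These events are disjoint for distinct $n$. The required probability is therefore at least
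$$\frac1L\cdot K\cdot\frac1{6L}\cdot\frac1{2Q}\ge\frac1{144L^4}.\qquad∎$$

### 7.2. The test

**Algorithm 7.1.** *E/i test for a short interval.*

INPUT: an interval $I\subseteq(x,2x]$ of length at most $h$, for $h$ as in Sec. 6.1, and an integer $\nu\ge1$.

INITIALIZATION: Draw $144L^4\nu$ independent random progressions.

COMPUTATIONS: Apply Algorithm 6.1 to $I$ and each progression. Certify inclusion if some parity is odd. Otherwise claim exclusion.

**Proposition 7.1.** *Algorithm 7.1 runs in time $O^*\bigl(\nu(xh)^{3/13}\bigr)$. It never certifies inclusion wrongly. If $I$ contains a prime, it claims exclusion with probability at most $e^{-\nu}$.*

*Proof.* The time bound follows from Theorem 1.4. An odd count is nonzero, so inclusion is always correct. For the last claim, apply Lemma 7.1 to the set of primes in $I$, and note that $\bigl(1-\frac1{144L^4}\bigr)^{144L^4\nu}\le e^{-\nu}$. ∎

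## 8. Overall complexity of our prime-finders

Put $h:=\lceil2x^{21/40}\rceil$. Then
$$(xh)^{3/13}=O\bigl(x^{\frac{61}{40}\cdot\frac3{13}}\bigr)=O(x^{183/520}).$$

**Observation 8.1.** *Every interval $(x_1,x_2]\subseteq(x,2x]$ of length at least $h$ contains a prime.*

*Proof.* Apply (F7) with $y=x_2$, noting that $y^{21/40}\le(2x)^{21/40}<h$. ∎

*Proof of Main Theorem 1.* If $I$ has length at least $h$, answer YES. Otherwise run Algorithm 7.1 and apply Proposition 7.1. ∎

**Algorithm 8.1.** *The next prime by subdivision.*

INPUT: integers $x$ and $\nu\ge1$.

INITIALIZATION: $I:=(x,x+h]$.

COMPUTATIONS: While $I$ contains more than one integer, split it at its midpoint, rounded down. Apply Algorithm 7.1 with parameter $\nu+L$ to the left part. Replace $I$ by the left part on inclusion and by the right part on exclusion.

OUTPUT: the remaining integer if it is prime, and FAILURE otherwise.

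*Proof of Main Theorem 2.* By Observation 8.1, the initial interval contains the least prime above $x$. This property persists as long as the tests are correct. There are at most $L$ tests, so some test errs with probability at most $Le^{-\nu-L}\le e^{-\nu}$. The time bound follows from Proposition 7.1. ∎

*Proof of Main Theorem 3.* Draw the progressions of Algorithm 7.1 once, with $\nu=3L$, and use them for all intervals. This takes $O(\log^6x)$ random bits. There are at most $(2x)^2\le4^L$ intervals with integer endpoints in $[x,2x]$. The probability that the algorithm of Theorem 1.1 errs on at least one of them is at most $4^Le^{-3L}\le2^{-L}<1/x$. Once the bits are fixed, the algorithm is deterministic. ∎

**Remark 8.1.** The gap theorem enters only through Observation 8.1. If the gaps between primes near $x$ are at most $x^{\theta+o(1)}$, where $4/9\le\theta<5/8$, the same proofs give the exponent $3(1+\theta)/13$. The Riemann Hypothesis allows $\theta=1/2$ [C20], and hence the exponent $9/26=0.346\ldots$.
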